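\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sos}{\textsc{SoS}}
\newcommand{\PC}{\textsc{PC}}
\newcommand{\CSP}{\textsc{CSP}}
\newcommand{\IMP}{\textsc{IMP}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Kn}{\mathrm{Kn}}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\bg}{{\boldsymbol\gamma}}
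\newcommand{\bd}{{\boldsymbol\delta}}

\title{A Dichotomy for the Degree Automatability\\ of Sum-of-Squares Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Sum-of-Squares (\sos) proof of low degree may need coefficients with exponentially many bits. Bortolotti, Mastrolilli and Vargas (2025) ruled this out, up to an additive error and a constant factor in the degree, whenever Polynomial Calculus (\PC) efficiently derives the truncated vanishing ideal. They verified this condition for two classes of constraint languages and asked about languages of bounded width.

We determine exactly which finite constraint languages admit such a coefficient bound. If the language has an idempotent Taylor polymorphism, every degree-$2d$ proof can be replaced by a degree-$O(d)$ proof with coefficients at most $2^{\poly(n)}$. There is no additive error and no derivability hypothesis. For every other language there are inequalities with constant-degree proofs that need doubly exponential coefficients in every fixed degree, even with additive error $1/2$. Both statements are unconditional.

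The same method shows that the \PC\ criterion applies to all languages that have bounded width with constants, and it proves the dichotomy for bounded-degree ideal membership suggested by Bulatov and Rafiey.

\medskip\noindent\textbf{\textit{Keywords---}} Sum of squares, Bit complexity, Polynomial calculus, Ideal membership, Cyclic polymorphisms, Constraint satisfaction problems.
\end{abstract}

\tableofcontents

\section{Introduction}

The search for a degree-$d$ \sos\ proof in $n$ variables is a semidefinite program of size $n^{O(d)}$. The ellipsoid method needs this program to have a solution of manageable magnitude, and O'Donnell~\cite{OD} showed that it may have none. One would like to tell from the constraints of a system whether this can happen. We do so for the systems that encode a Constraint Satisfaction Problem (\CSP) over a fixed language.

\paragraph{Polynomial systems from \CSP s.}
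Fix a set $D\subset\mathbb Q$ of size $q\ge2$ and a finite set $\Gamma$ of relations on $D$. Let $\Gamma^*$ be $\Gamma$ together with all singleton unary relations. An instance of $\CSP(\Gamma)$ on $x_1,\dots,x_n$ is encoded by a system $\cP$ containing the domain polynomials $\prod_{c\in D}(x_i-c)$ and one rational polynomial $f_C$ for each constraint $C$. This polynomial involves only the variables of $C$, and over $D$ it vanishes exactly when $C$ holds. We allow any such encoding of bit size $\poly(n)$ in which a constant $\rho$ bounds the arities and the degrees of the $f_C$. We call $\cP$ a \emph{$\Gamma$-system}. Its solution set is $V\subseteq D^n$, and $I_d(V)$ is the space of polynomials of degree at most $d$ vanishing on $V$. As in~\cite{BMV}, $d$ is a constant and $\|r\|_\infty$ is the largest absolute value of a coefficient of $r$.

\begin{definition}[\sos\ proof]
An \emph{\sos\ proof} of $r\ge0$ from $\cP$ is an identity $r=\mathbf v^{\mathsf T}G\mathbf v+\sum_{f\in\cP}h_ff$, where $\mathbf v$ is a vector of distinct monomials and $G\succeq0$. Its \emph{degree} is the largest degree of a term. Its \emph{magnitude} is the largest absolute value of an entry of $G$ or a coefficient of some $h_f$. A \emph{refutation} is a proof of $-1\ge0$.
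\end{definition}

In~\cite{BMV}, O'Donnell's question is phrased as asking when the following holds for inputs $r$ of polynomial bit size.
\begin{itemize}
\item[(P)] Whenever $r\ge0$ has a proof of degree $2d$ and $\varepsilon>0$, the inequality $r+\varepsilon\ge0$ has a proof of degree $O(d)$ and magnitude $2^{\poly(n^d,\log(1/\varepsilon))}$.
\end{itemize}

\paragraph{The \PC\ criterion.}
Polynomial Calculus derives polynomials from $\cP$ by linear combinations and by multiplication with variables. The main theorem of~\cite{BMV} links it to (P).

\begin{theorem}[\PC\ criterion~\cite{BMV}]\label{th:pc}
A polynomial system over a finite domain satisfies \textup{(P)} if $I(V)$ has a $2d$-truncated graded lexicographic Gr\"obner basis with coefficients at most $2^{\poly(n^d)}$ whose elements have \PC\ derivations of degree $O(d)$ and size $\poly(n^d)$.
\end{theorem}

The hypothesis is verified in~\cite{BMV} for languages closed under a semilattice operation or the dual discriminator. Bounded width is handled there only for refutations, and the general case is left open. The criterion also has a built-in limit: it needs low-degree proofs of all true low-degree identities. These do not exist for linear equations modulo $2$~\cite{GriPar}. Finally, it is only a sufficient condition.

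\subsection*{References to the related literature}

The first criterion for (P), based on Nullstellensatz proofs, is due to Raghavendra and Weitz~\cite{RW}. Further positive results concern the moment side of the hierarchy~\cite{GPS} and symmetric systems~\cite{BMPV}. Boolean counterexamples were given in~\cite{RW} and by Hakoniemi~\cite{Hak}. Hakoniemi's system uses knapsack equations on many variables, and he asked what happens for CNFs.

Two recent papers are closest to ours. Bortolotti and Mastrolilli~\cite{BM} develop reductions for \PC\ derivations and complete their Boolean classification. They extend the applications of Theorem~\ref{th:pc} to the median on a chain and to fixed-value majorities on three elements. Mastrolilli~\cite{Mas26} gives a Boolean criterion with no additive error, assuming small \sos\ proofs of both signs of each Gr\"obner basis element. He applies it to Min-closed and Max-closed linear inequalities. Those may have unbounded arity, so that application is not covered by our results. Both papers still require the truncated ideal to be derivable.

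The problem $\IMP_d(\Gamma)$ asks whether a given polynomial of degree at most $d$ lies in $I_d(V)$. Its study was begun by Mastrolilli~\cite{Mas21}. Bulatov and Rafiey~\cite{BR,BRab} solved it for semilattice, dual discriminator and affine languages. They proved it coNP-complete for $d\ge q(q-1)$ when $\CSP(\Gamma^*)$ is NP-complete, and suggested that it is tractable whenever $\CSP(\Gamma^*)$ is. To our knowledge this was open even for majority polymorphisms.

\subsection{Our contributions}

An operation $t:D^p\to D$ is a \emph{polymorphism} of $\Gamma$ if it preserves each relation when applied coordinatewise. It is \emph{idempotent} if $t(x,\dots,x)=x$, and \emph{cyclic} if $t(x_1,\dots,x_p)=t(x_2,\dots,x_p,x_1)$. We call $\Gamma$ \emph{Taylor} if it has an idempotent cyclic polymorphism of prime arity. By~\cite{BK}, this is equivalent to having an idempotent Taylor polymorphism. Unless $\mathrm P=\mathrm{NP}$, these are exactly the languages for which $\CSP(\Gamma^*)$ is tractable~\cite{BJK,Bul,Zhuk}.

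\subsubsection*{Taylor criterion}

\begin{theorem}[Taylor criterion]\label{th:main}
Let $\Gamma$ be Taylor, let $\cP$ be a $\Gamma$-system, and let $d\ge\rho$. If $r\ge0$ has an \sos\ proof of degree $2d$ from $\cP$, then $r\ge0$ has an \sos\ proof from $\cP$ of degree at most $12(q-1)d+\rho$ and magnitude at most $2^{\poly(n)}\|r\|_\infty$.
\end{theorem}

The proof uses the given axioms, and $V$ may be empty. The theorem covers all the language classes of~\cite{BMV,BM}, all majority and Mal'tsev languages, and all $\Gamma$ such that $\Gamma^*$ has bounded width. In particular, it covers languages for which Theorem~\ref{th:pc} is inapplicable.

\begin{corollary}\label{cor:search}
Under the same hypotheses, given rational $r$ and $\varepsilon>0$, a rational proof of $r+\varepsilon\ge0$ of degree at most $12(q-1)d+\rho$ can be found in time polynomial in $n$ and the bit sizes of $r$ and $\varepsilon$. In particular, if $\cP$ has a refutation of degree $2d$, then one of degree $O(d)$ can be found in polynomial time.
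\end{corollary}

\subsubsection*{The criterion is necessary}

\begin{theorem}\label{th:lower}
Suppose $\Gamma$ is not Taylor. There is a constant $d_0$ with the following property. For every fixed $d'$ and infinitely many $n$, there are a $\Gamma$-system on $n$ variables and a polynomial $r$ of bit size $O(\log n)$ such that
\begin{enumerate}
\item $r\ge0$ has an \sos\ proof of degree $2d_0$;
\item every \sos\ proof of $r+\frac12\ge0$ of degree at most $2d'$ has magnitude $2^{2^{\Omega(n)}}$.
\end{enumerate}
For $3$-CNFs one can take $r=-1$.
\end{theorem}

Thus \emph{\textup{(P)} holds for all $\Gamma$-systems and all $d$ if and only if $\Gamma$ is Taylor}. Every language for which Theorem~\ref{th:pc}, or any other criterion, yields (P) is therefore covered by Theorem~\ref{th:main}.

\subsubsection*{Ideal membership and bounded width}

\begin{theorem}\label{th:imp}
Fix $d$.
\begin{enumerate}
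\item If $\Gamma$ is Taylor, then a basis of $I_d(V)$ and the reduced $d$-truncated Gr\"obner basis can be computed in polynomial time. Hence $\IMP_d(\Gamma)\in\mathrm P$.
\item If $\Gamma^*$ has bounded width, then every rational $f\in I_d(V)$ has a \PC\ derivation from $\cP$ of degree $2(q-1)d+O(1)$, computable in polynomial time. Hence the hypothesis of Theorem~\ref{th:pc} holds.
\end{enumerate}
\end{theorem}

The first part completes the dichotomy suggested in~\cite{BR}. The second answers the question of~\cite{BMV}. There the constants cannot be omitted: a language in which the all-zero tuple satisfies every relation has bounded width, but need not be Taylor.

\subsubsection*{Outline of the techniques}

\begin{enumerate}
\item \textbf{A congruence for cyclic operations.} Extended multilinearly to integer vectors, a cyclic operation satisfies $t(\nu,\dots,\nu)\equiv\nu\pmod p$. It follows that the low-degree identities of a set closed under $t$ are generated by identities in few variables.
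\item \textbf{Spectral amplification.} Polymorphisms also act on pseudo-distributions. The congruence shows that applying $t$ repeatedly produces a moment matrix whose eigenvalues are at least $2^{-\poly(n)}$ away from those local identities. This matrix replaces the moment matrix of the true solutions used in~\cite{RW,BMV}.
\item \textbf{A gap between scales.} The pigeonhole principle gives a scale at which every local event either has a small proof of impossibility or has no such proof of much larger size. Duality then supplies the initial pseudo-distribution.
\item \textbf{Matchings of non-integer size.} For the lower bound we write a chain of knapsack equations, as in~\cite{Hak}, as a $3$-CNF using matchings. We extend the knapsack functional to the matching variables.
\end{enumerate}

\subsection{Structure of the article}

Section~\ref{sec:prelim} sets up the notation. Section~\ref{sec:linear} carries out the first two steps above. Theorems~\ref{th:main}, \ref{th:imp} and~\ref{th:lower} are proved in Sections~\ref{sec:main}, \ref{sec:imp} and~\ref{sec:lower}. Section~\ref{sec:concl} lists open questions, and the appendix proves Corollary~\ref{cor:search}.

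\section{Preliminaries}\label{sec:prelim}

Implicit constants and polynomials may depend on $D$, $\Gamma$, $\rho$, the bound on the encoding size, and the fixed degrees under discussion. Constants hidden in statements about \emph{degrees} of the form $O(d)$ or $O(1)$ do not depend on $d$.

\subsection*{Local functions}

A \emph{partial assignment} is a tuple $a\in D^S$ with $S\subseteq[n]$. We put $|a|=|S|$ and let $e_a:D^n\to\{0,1\}$ be the indicator of $x_S=a$. Let $\cJ_k$ be the real span of the $e_a$ with $|a|\le k$. It contains the functions defined by polynomials of degree at most $k$. Each function on $D^n$ is given by a unique \emph{reduced} polynomial, of degree less than $q$ in each variable. For a member of $\cJ_k$ this polynomial has degree at most $(q-1)k$. We write $\|f\|=\max_{x\in D^n}|f(x)|$, and $U(f)$ for the average of $f$ over $D^n$.

\begin{lemma}\label{lem:norms}
Fix $k$.
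\begin{enumerate}
\item On $\cJ_k$, the norms $\|f\|$, $U(f^2)^{1/2}$ and the largest coefficient of the reduced polynomial agree up to a factor $\poly(n)$.
\item There is $\Lambda=2^{\poly(n)}$ such that, if $f$ is in the span of a set of indicators $e_a$ with $|a|\le k$, then $f=\sum c_ae_a$ over that set with $\sum|c_a|\le\Lambda\|f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an orthonormal basis of the functions on $D$ that contains $1$. Products with at most $k$ nonconstant factors form an orthonormal basis of $\cJ_k$. There are $\poly(n)$ of them, and the changes of basis to and from reduced monomials have bounded entries. This gives the first part. For the second, choose a maximal independent subset of the indicators, and equally many points on which their $0/1$ evaluation matrix is invertible. Apply Cramer's rule.
\end{proof}

\subsection*{Certificates}

A partial assignment is \emph{violating} if it assigns all variables of some constraint and fails that constraint.

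\begin{definition}
A \emph{level-$K$ certificate} for $f\in\cJ_{2K}$ is an identity of functions
\[
f=\sigma+\sum_a c_ae_a,
\]
where $\sigma$ is a sum of squares of members of $\cJ_K$, the $c_a$ are real, and $a$ ranges over violating assignments with $|a|\le2K$. Its \emph{weight} is $U(\sigma)+\sum|c_a|$.
\end{definition}

\begin{lemma}\label{lem:translate}
\begin{enumerate}
\item If a polynomial $r$ of degree at most $2K(q-1)+\rho$ has a level-$K$ certificate of weight $w$, then $r\ge0$ has an \sos\ proof of degree at most $2K(q-1)+\rho$ and magnitude at most $2^{\poly(n)}(w+\|r\|_\infty)$.
\item Let $d\ge\rho$. Every product $hf$ of degree at most $2d$ with $f\in\cP$ is, as a function, a combination of violating $e_a$ with $|a|\le3d$. A proof of degree $2d$ and magnitude $B$ gives a level-$2d$ certificate of weight at most $2^{\poly(n)}B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write the functions squared in $\sigma$ as reduced polynomials. By Lemma~\ref{lem:norms}, the resulting Gram matrix has trace at most $\poly(n)U(\sigma)$. If $a$ violates $C$, replace $e_a$ by the polynomial $e_af_C/f_C(a)$, noting that $|f_C(a)|\ge2^{-\poly(n)}$. The difference between $r$ and the resulting polynomial vanishes on $D^n$. Division by the domain polynomials expresses it without raising the degree and with coefficient growth $\poly(n)$.

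(2) A monomial of degree at most $2d$ times $f_C$ is a function of at most $3d$ variables, including those of $C$, and it vanishes where $C$ holds. Expand it in indicators. The domain polynomials define the zero function.
\end{proof}

\subsection*{Pseudo-distributions and polymorphisms}

A \emph{pseudo-distribution of level $\ell$} is a linear map $\lambda:\cJ_{2\ell}\to\R$ with $\lambda(1)=1$ and $\lambda(g^2)\ge0$ for all $g\in\cJ_\ell$. We do not require it to respect the constraints. For $|S|\le\ell$, the numbers $\lambda(e_a)$ form a probability distribution $\lambda_S$ on $D^S$.

Let $s:D^k\to D$ act coordinatewise on $(D^n)^k$. If $f$ depends only on $x_S$, then $f\circ s$ is a combination of tensors $e_{a^1}\otimes\dots\otimes e_{a^k}$ with all $a^j\in D^S$. So $f\in\cJ_j$ implies $f\circ s\in\cJ_j^{\otimes k}$, and we may define
\[
\lambda^s(f)=\lambda^{\otimes k}(f\circ s).
\]
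The form $(F,F')\mapsto\lambda^{\otimes k}(FF')$ on $\cJ_\ell^{\otimes k}$ is a tensor power of a positive semidefinite form. Hence $\lambda^s$ is a pseudo-distribution of level $\ell$. By Cauchy--Schwarz, for $g,\eta_1,\dots,\eta_k\in\cJ_\ell$,
\begin{equation}\label{eq:cs}
\big|\lambda^{\otimes k}\big((g\circ s)\cdot(\eta_1\otimes\dots\otimes\eta_k)\big)\big|^2\le\lambda^s(g^2)\prod_j\lambda(\eta_j^2).
\end{equation}
For $|S|\le\ell$, the marginal $(\lambda^s)_S$ is the law of $s(a^1,\dots,a^k)$ for independent $a^j\sim\lambda_S$. So if $A\subseteq D^S$ is closed under $s$, then
\begin{equation}\label{eq:union}
(\lambda^s)_S(D^S\setminus A)\le k\,\lambda_S(D^S\setminus A).
\end{equation}

We use the following known facts; see also the survey~\cite{BKW}. A relation is \emph{pp-definable} in a language if it is defined by an existentially quantified conjunction of relations of the language and equalities.

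\begin{theorem}[\cite{BJK,BK,Bul,Zhuk}]\label{th:known}
If $\Gamma$ is Taylor, then $\CSP(\Gamma^*)\in\mathrm P$. Otherwise there are $D'\subseteq D$ and a surjection $\chi:D'\to\{0,1\}$ such that the coordinatewise preimage $\chi^{-1}(C)$ of every Boolean relation $C$ is pp-definable in $\Gamma^*$.
\end{theorem}

\section{Linear relations under a cyclic operation}\label{sec:linear}

Fix an idempotent cyclic operation $t$ on $D$ of prime arity $p$, and put $\ell=3d$. Let $t_1=t$. Let $t_{h+1}$ be $t$ applied to $p$ copies of $t_h$ on disjoint sets of arguments, so that $t_h$ has arity $p^h$.

\subsection{A congruence modulo $p$}

Let $A\subseteq D^S$ be closed under $t$. Extend $t$ multilinearly to $\R^A$ by
\[
t(\nu_1,\dots,\nu_p)(a)=\sum_{t(a_1,\dots,a_p)=a}\nu_1(a_1)\cdots\nu_p(a_p),
\]
and likewise $t_h$. The next lemma is the necklace proof of Fermat's little theorem.

\begin{lemma}\label{lem:frob}
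For $\nu\in\Z^A$ and $h\ge1$, we have $t_h(\nu,\dots,\nu)\equiv\nu\pmod p$.
\end{lemma}

\begin{proof}
Cyclic shifts split the nonconstant tuples of $A^p$ into orbits of size $p$. Both $t$ and $\prod_j\nu(a_j)$ are constant on each orbit. The constant tuple $(a,\dots,a)$ contributes $\nu(a)^p\equiv\nu(a)$ at $a$. This proves the case $h=1$, and the rest follows by induction.
\end{proof}

A \emph{congruence} of $A$ is an equivalence relation compatible with $t$.

\begin{lemma}\label{lem:basis}
Let $|S|\le d$, let $\Theta$ be a set of congruences of $A$, and let $J\subseteq\R^A$ consist of the vectors that sum to zero on every class of every $\theta\in\Theta$. There are $\nu_1,\dots,\nu_e\in J$ with entries $O(1)$ such that, for all $h\ge1$ and $g\in J$,
\[
\max_{a}|g(a)|\le2^{O(p^h)}\max_i|\langle g,t_h(\nu_i,\dots,\nu_i)\rangle|.
\]
\end{lemma}

\begin{proof}
The space $J$ is rational and is one of $O(1)$ possible spaces. Fix a basis $\nu_1,\dots,\nu_e$ of the lattice $J\cap\Z^A$, and put $\nu_i'=t_h(\nu_i,\dots,\nu_i)$.

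For $\theta\in\Theta$, the map $\R^A\to\R^{A/\theta}$ that sums over classes commutes with $t_h$ and kills $\nu_i$. Hence $\nu_i'\in J$. By Lemma~\ref{lem:frob}, $(\nu_i'-\nu_i)/p\in J\cap\Z^A$. So the integer matrix expressing the $\nu_i'$ in the basis is congruent to the identity modulo $p$, and its determinant is a nonzero integer.

This matrix has size $O(1)$. Its entries are $2^{O(p^h)}$, because $\|\nu_i'\|_1\le\|\nu_i\|_1^{p^h}$. The entries of its inverse are therefore $2^{O(p^h)}$ as well. Finally, the numbers $\langle g,\nu_i\rangle$ bound $g\in J$ up to a constant factor.
\end{proof}

\subsection{Coherent families}

\begin{definition}
A \emph{coherent family} $R$ consists of nonempty sets $R_S\subseteq D^S$ for $|S|\le\ell$, each closed under $t$, such that $R_T$ projects onto $R_S$ whenever $S\subseteq T$. We write $a\in R$ if $a$ lies in some $R_S$. We define two spaces.
\begin{itemize}
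\item $\cN(R)$ is spanned by the $e_a$ with $|a|\le\ell$ and $a\notin R$.
\item $\cK(R)$ is spanned by the differences $g-g'$, where $g$ depends only on $x_S$, $g'$ depends only on $x_T$, $|S|,|T|\le d$, and $g=g'$ on $R_{S\cup T}$.
\end{itemize}
\end{definition}

A generator of $\cK(R)$ times $e_b$, with $|b|\le d$, is a function of a set $S'$ of at most $3d$ variables that vanishes on $R_{S'}$. Hence
\begin{equation}\label{eq:KN}
\cK(R)\cdot\cJ_d\subseteq\cN(R).
\end{equation}

List the sets of size at most $d$ as $S_1,\dots,S_m$. For $j<i$, let $G_{ij}$ be the bipartite graph with sides $R_{S_i}$ and $R_{S_j}$ in which each $b\in R_{S_i\cup S_j}$ is an edge joining its two restrictions. It has no isolated vertices. Its components define an equivalence $\theta_{ij}$ on $R_{S_i}$.

This equivalence is a congruence (the usual linking congruence). Indeed, if $a,a'$ have a common neighbour, then so do $t(a,a_2,\dots,a_p)$ and $t(a',a_2,\dots,a_p)$, as one sees by applying $t$ to edges. The same holds in each argument, and transitivity does the rest.

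Let $J_i$ be the space of Lemma~\ref{lem:basis} for $A=R_{S_i}$ and $\Theta=\{\theta_{ij}:j<i\}$. We view its elements as functions of $x_{S_i}$ that are zero outside $R_{S_i}$.

\begin{lemma}\label{lem:decomp}
$\cJ_d=\cK(R)+J_1+\dots+J_m$.
\end{lemma}

\begin{proof}
We show by induction on $i$ that each function of $x_{S_i}$ lies in the right-hand side. Its part outside $R_{S_i}$ is in $\cK(R)$. By the definition of $J_i$, the remainder is an element of $J_i$ plus a combination of indicators of $\theta_{ij}$-classes with $j<i$. Such a class is one side of a component of $G_{ij}$. Modulo $\cK(R)$, its indicator equals the indicator of the other side, which is a function of $x_{S_j}$.
\end{proof}

\subsection{Spectral amplification}

Let $h\ge1$ be minimal with $k:=p^h\ge m$. Then $k\le pm=\poly(n)$.

\begin{proposition}\label{prop:amp}
There is a constant $c$ with the following property. Let $R$ be a coherent family, and let $\lambda$ be a pseudo-distribution of level $\ell$ with $\lambda(e_a)\ge\tau>0$ for all $a\in R$. Put $\mu=\lambda^{t_h}$. Then, for all $g_i\in J_i$,
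\[
\mu\Big(\big(\textstyle\sum_ig_i\big)^2\Big)\ge(\tau/c)^{km}\Big(\sum_i\|g_i\|\Big)^2.
\]
\end{proposition}

\begin{proof}
Fix $i$ and one of the vectors $\nu\in J_i$ given by Lemma~\ref{lem:basis}. We build a functional that detects $g_i$ and ignores $g_1,\dots,g_{i-1}$.

For $j<i$, choose real weights $\nu^j$ on $R_{S_i\cup S_j}$ with marginal $\nu$ on $S_i$ and marginal $0$ on $S_j$. This is possible because $\nu$ sums to zero on each component of $G_{ij}$: solve the equations on a spanning forest, starting at the leaves. The weights have absolute value at most $\|\nu\|_1$. For $i\le j\le k$, put $\nu^j=\nu$ on $R_{S_i}$. Define
\[
\eta_j=\sum_b\frac{\nu^j(b)}{\lambda(e_b)}\,e_b\in\cJ_{2d}\qquad(j=1,\dots,k).
\]
Then $\lambda(\eta_j^2)=O(1/\tau)$. Moreover, $\lambda(f\eta_j)=\sum_a\nu(a)f(a)$ for every $j$ and every function $f$ of $x_{S_i}$. If $j<i$ and $f$ is a function of $x_{S_j}$, then $\lambda(f\eta_j)=0$.

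For $g\in\cJ_d$ put
\[
\psi(g)=\lambda^{\otimes k}\big((g\circ t_h)\cdot(\eta_1\otimes\dots\otimes\eta_k)\big),
\qquad |g|_\mu=\mu(g^2)^{1/2}.
\]
If $j<i$, then $\psi(g_j)=0$, since $g_j\circ t_h$ is a combination of tensor products of functions of $x_{S_j}$ and the $j$-th factor gives zero. Expanding $g_i\circ t_h$ in the same way gives $\psi(g_i)=\langle g_i,t_h(\nu,\dots,\nu)\rangle$. By~\eqref{eq:cs}, $|\psi(g)|\le O(1/\tau)^{k/2}|g|_\mu$ for all $g\in\cJ_d$. Also $|g_j|_\mu\le\|g_j\|$, because $\mu_{S_j}$ is a probability distribution.

Now take $g=\sum_jg_j$. Then $\psi(g_i)=\psi(g)-\sum_{j>i}\psi(g_j)$. Letting $\nu$ vary and applying Lemma~\ref{lem:basis}, we get
\[
\|g_i\|\le O(1/\tau)^{k/2}\Big(|g|_\mu+\sum_{j>i}\|g_j\|\Big).
\]
So for a suitable $c$ the numbers $u_i=|g|_\mu+\sum_{j\ge i}\|g_j\|$ satisfy $u_i\le(c/\tau)^{k/2}u_{i+1}$. Since $u_{m+1}=|g|_\mu$, the claim follows.
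\end{proof}

Applied to a true distribution, the proposition describes the low-degree identities of any set closed under $t$.

\begin{theorem}[Local generation]\label{th:local}
Let $V\subseteq D^n$ be closed under $t$. A function in $\cJ_d$ vanishes on $V$ if and only if it is a combination of indicators $e_a$ with $|a|\le2d$ such that $a$ has no extension in $V$.
\end{theorem}

\begin{proof}
The ``if'' direction and the case $V=\emptyset$ are clear. Otherwise the projections of $V$ form a coherent family $R$. Let $\lambda$ be the uniform distribution on $V$. Then $\mu=\lambda^{t_h}$ is also a distribution on $V$.

Let $f\in\cJ_d$ vanish on $V$, and write $f=f_0+\sum g_i$ as in Lemma~\ref{lem:decomp}. Members of $\cK(R)$ vanish on $V$, so $\sum g_i$ does too. Proposition~\ref{prop:amp} forces every $g_i$ to be zero. Hence $f\in\cK(R)$, and each generator of $\cK(R)$ has the required form.
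\end{proof}

Some hypothesis on $V$ is needed. For the set of unit vectors in $\{0,1\}^n$ with $n\ge3$, the conclusion fails for $d=1$ and $x_1+\dots+x_n-1$.

\section{Taylor criterion}\label{sec:main}

\subsection{Projection with an approximate functional}

We first extend the projection argument of Raghavendra and Weitz~\cite{RW}. The functional below need not come from solutions, and it need not vanish on the identities being used. Here $\cP$ may be any polynomial system over $D$.

\begin{proposition}\label{prop:project}
Let $E=\cK+\cW\subseteq\cJ_d$ be linear spaces, with $E$ containing all polynomials of degree at most $d$. Let $\cN\subseteq\cJ_\ell$ be a linear space containing $\cK\cdot E$ and all multiples of axioms of degree at most $2d$. Suppose $\delta>0$ and a linear functional $\mu$ on $\cJ_\ell$ satisfy
\[
|\mu(f)|\le\Lambda\|f\|\ \text{ on }\cJ_\ell,\qquad
\mu(g^2)\ge\delta\|g\|^2\ \text{ on }\cW,\qquad
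|\mu(f)|\le\tfrac\delta2\|f\|\ \text{ on }\cN.
\]
If $r\ge0$ has a proof of degree $2d$, then $r=\sigma+f$ as functions, where $f\in\cN$, $\sigma$ is a sum of squares from $E$, and $\|\sigma\|\le(1+2\Lambda/\delta)\|r\|$.
\end{proposition}

\begin{proof}
The given proof shows that $r-\sum g_j^2\in\cN$ for some $g_j\in E$. Choose $w_j\in\cW$ with $g_j-w_j\in\cK$. Then $g_j^2-w_j^2\in\cK\cdot E\subseteq\cN$. With $\sigma=\sum w_j^2$ and $f=r-\sigma\in\cN$,
\[
\delta\|\sigma\|\le\delta\sum\|w_j\|^2\le\mu(\sigma)=\mu(r)-\mu(f)\le\Lambda\|r\|+\tfrac\delta2(\|r\|+\|\sigma\|).\qedhere
\]
\end{proof}

The proof of Theorem~\ref{th:pc} in~\cite{BMV} uses the case where $\mu$ is uniform on $V$ and $\cN=I_{2d}(V)$. Its hypothesis serves to prove the members of $\cN$. We instead choose a smaller $\cN$ whose members have small proofs by construction.

\subsection{Choosing a scale}

Let $\cP$ be a $\Gamma$-system. Put $K=2\ell=6d$, and let $N=\poly(n)$ be the number of partial assignments with $|a|\le\ell$. For $B\ge1$ define
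\[
Z(B)=\{a:\ |a|\le\ell,\ -e_a\text{ has a level-$K$ certificate of weight at most }B\}.
\]
These sets increase with $B$ and contain all violating $a$ with $|a|\le\ell$. Let $M>6Nq^\ell$ be a parameter, fixed below. By the pigeonhole principle, some $B\in\{1,M,\dots,M^N\}$ satisfies $Z(B)=Z(MB)$. Call this set $Z$, and let $H$ be the set of the remaining assignments with $|a|\le\ell$.

\begin{lemma}\label{lem:scale}
If $H\ne\emptyset$, there is a pseudo-distribution $\lambda$ of level $\ell$ with $\lambda(e_a)\ge1/(2N)$ for $a\in H$ and $\lambda(e_b)\le3/M$ for $b\in Z$.
\end{lemma}

\begin{proof}
The functions with a level-$K$ certificate of weight at most $MB$ form a convex set containing $0$. It is compact, since $U(\sigma)$ is the trace of a Gram matrix of $\sigma$ in an orthonormal basis.

For $a\in H$, this set does not contain $-e_a$. Separation gives a linear functional $\varphi$ on $\cJ_{2K}$ with $\varphi(e_a)=1$ and $\varphi\ge-1$ on the set. By scaling, $\varphi(f)\ge-w/(MB)$ whenever $f$ has a certificate of weight $w$. Define
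\[
\lambda_a(f)=\varphi(e_af)+\frac{U(f)}{MB}\qquad(f\in\cJ_{2\ell}).
\]
For $g\in\cJ_\ell$, the function $e_ag^2=(e_ag)^2$ has a certificate of weight at most $U(g^2)$. So $\lambda_a(g^2)\ge0$. Also $1\le\lambda_a(1)\le2$ and $\lambda_a(e_a)\ge1$. For $b\in Z$, the identity
\[
-e_ae_b=-e_b+(e_b-e_ae_b)^2
\]
gives a certificate of weight at most $B+1\le2B$. Hence $\lambda_a(e_b)\le3/M$. Take $\lambda$ to be the average of $\lambda_a/\lambda_a(1)$ over $a\in H$.
\end{proof}

\subsection{Closing under the polymorphism}

Now let $t$ be an idempotent cyclic polymorphism of $\Gamma$ of prime arity. Let $R_S$ be the closure under $t$ of $H_S=H\cap D^S$.

\begin{lemma}\label{lem:close}
If $H\ne\emptyset$, then $R$ is a coherent family with no violating member. There is a pseudo-distribution $\lambda'$ of level $\ell$ with
\[
\lambda'(e_a)\ge\tau:=(2N)^{-q^\ell-1}\quad(a\in R),\qquad
\lambda'(e_b)\le3q^{2\ell}/M\quad(b\notin R,\ |b|\le\ell).
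\]
\end{lemma}

\begin{proof}
Take $\lambda$ from Lemma~\ref{lem:scale}, and let $S\subseteq T$ with $|T|\le\ell$. The restriction of a member of $H_T$ has probability at least $1/(2N)>3/M$, so it lies in $H_S$. A member of $H_S$ has an extension to $T$ of probability at least $1/(2Nq^\ell)>3/M$, and this extension lies in $H_T$. So $H_T$ projects onto $H_S$. In particular, every $H_S$ is nonempty. Projection commutes with closure under $t$, so $R$ is coherent. It has no violating member, because $H$ has none and $t$ preserves the constraints.

Let $a\in R_S$. Then $a$ is obtained from the list of elements of $H_S$ by an operation $s$ of arity $|H_S|\le q^\ell$ built from $t$ and projections. Hence $\lambda^s(e_a)\ge(2N)^{-q^\ell}$. Every $R_T$ is closed under $s$, and $D^T\setminus R_T\subseteq Z$. By~\eqref{eq:union}, $\lambda^s(e_b)\le q^\ell\cdot q^\ell\cdot3/M$ for $b\notin R$. Let $\lambda'$ be the average of these $\lambda^s$ over the at most $N$ choices of $a$.
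\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\delta=(\tau/c)^{km}$ with $\tau$ from Lemma~\ref{lem:close} and $c,k,m$ from Proposition~\ref{prop:amp}. Let $\Lambda$ be given by Lemma~\ref{lem:norms} for $\cJ_\ell$. None of these numbers depends on $M$. We can therefore fix $M=2^{\poly(n)}$ with
\[
M>6Nq^\ell\qquad\text{and}\qquad 3kq^{3\ell}\Lambda/M\le\delta/2.
\]
Then $B\le M^N=2^{\poly(n)}$. We claim that
\begin{equation}\label{eq:goal}
r=\sigma+\sum_{b\in Z}c_be_b,\qquad \|\sigma\|+\sum|c_b|\le2^{\poly(n)}\|r\|,
\end{equation}
with $\sigma$ a sum of squares from $\cJ_d$. If $H=\emptyset$, this follows from Lemma~\ref{lem:norms} with $\sigma=0$.

Otherwise, apply Proposition~\ref{prop:project} with
\[
E=\cJ_d,\quad\cK=\cK(R),\quad\cW=\textstyle\sum_iJ_i,\quad\cN=\cN(R),\quad\mu=(\lambda')^{t_h}.
\]
The conditions on the spaces hold by Lemma~\ref{lem:decomp}, by~\eqref{eq:KN}, and by Lemma~\ref{lem:translate}(2), since $R$ has no violating member. The first inequality on $\mu$ follows from Lemma~\ref{lem:norms} and $0\le\mu(e_a)\le1$. The second follows from Proposition~\ref{prop:amp}. For the third, \eqref{eq:union} gives $\mu(e_b)\le3kq^{3\ell}/M$ for $b\notin R$. By Lemma~\ref{lem:norms} and the choice of $M$, we get $|\mu(f)|\le\delta\|f\|/2$ on $\cN(R)$.

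Thus $r=\sigma+f$ with $f\in\cN(R)$ and $\|\sigma\|,\|f\|\le2^{\poly(n)}\|r\|$. Assignments outside $R$ lie in $Z$, so Lemma~\ref{lem:norms} gives~\eqref{eq:goal}.

For $b\in Z$, the function $e_b$ is a square and $-e_b$ has a level-$K$ certificate of weight at most $B$. So~\eqref{eq:goal} yields a level-$6d$ certificate for $r$ of weight at most $2^{\poly(n)}\|r\|$. Lemma~\ref{lem:translate}(1) completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:imp}}\label{sec:imp}

\paragraph{Taylor languages.}
By Theorem~\ref{th:known}, we can list in polynomial time all $a$ with $|a|\le2d$ that have no extension in $V$. By Theorem~\ref{th:local}, a polynomial of degree at most $d$ lies in $I_d(V)$ exactly when its reduction is in the span of the corresponding $e_a$. This is a rational linear system of polynomial size, and solving it gives a basis of $I_d(V)$. Put the basis in reduced echelon form for the graded lexicographic order. The rows whose leading monomials are minimal under divisibility form the reduced truncated Gr\"obner basis.

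\paragraph{Bounded width.}
That $\Gamma^*$ has bounded width means that, for some constant $w\ge\rho$, the following process deletes the empty assignment on every unsatisfiable instance. Among assignments with $|b|\le w$, delete $b$ if
\begin{enumerate}
\item[(a)] $b$ is violating, or
\item[(b)] a restriction of $b$ has been deleted, or
\item[(c)] $|b|<w$ and, for some further variable, all $q$ extensions of $b$ to it have been deleted.
\end{enumerate}
Such languages are Taylor~\cite{BKW}. By Theorem~\ref{th:local}, modulo the domain polynomials $f$ is a combination of $e_a$ with $|a|\le2d$ and $a$ not extendable. Linear algebra finds the coefficients in polynomial time. So it suffices to derive each such $e_a$.

We multiply a refutation by an indicator, as~\cite{BMV} does for Horn formulas. Run the process on the instance with the added unary constraints $x_S=a$. For each deleted $b$, we derive the reduced polynomial of $e_ae_b$ from $\cP$.

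In case (a), this polynomial is zero if $b$ violates an added constraint. If $b$ violates an original constraint $C$, it is the reduction of $e_ae_bf_C/f_C(b)$. In case (b), multiply the earlier line by $e_b$ and reduce. In case (c), add the $q$ earlier lines. Each step takes $O(1)$ lines of polynomial bit size and degree at most $(q-1)(2d+2w)+\rho$. There are $\poly(n)$ steps, and the last one derives $e_a$.

By the first part, the reduced $2d$-truncated Gr\"obner basis has polynomial bit size. Applying the above to its elements verifies the hypothesis of Theorem~\ref{th:pc}.\qed

\section{Proof of Theorem~\ref{th:lower}}\label{sec:lower}

We first treat Boolean formulas and then pass to an arbitrary language that is not Taylor.

\begin{proposition}\label{prop:cnf}
For every fixed $K$ and every $L\ge1$ there is a $3$-CNF $\Phi$ on $n=\Theta(L)$ variables such that $-1$ has a level-$2$ certificate, but every level-$K$ certificate for $-1$ has weight at least $2^{2^L}/\poly(n)$.
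\end{proposition}

The repeated squaring below comes from~\cite{OD}, and its knapsack form from~\cite{RW,Hak}. The additional work is to replace the wide equations by clauses without losing the lower bound.

\subsection{The formula}

Let $\kappa$ be a large integer depending only on $K$. Take blocks $X_0,\dots,X_L$ of $2\kappa$ Boolean variables, and let $\Sigma_i$ be the sum of block $X_i$. Put
\[
\kappa_i=\kappa\ \ (i<L),\qquad\kappa_L=0,\qquad g_i=\Sigma_i-\kappa_i,\qquad y_i=2^{-2^i}.
\]
The equations $g_0=\frac12$ and $g_i=g_{i-1}^2$ can be written as
\[
E_0:\ 2\Sigma_0=2\kappa+1,\qquad
E_i:\ \Sigma_{i-1}^2+\kappa^2+\kappa_i=2\kappa\Sigma_{i-1}+\Sigma_i\quad(1\le i\le L).
\]
Expand $E_i$ as $\sum_{\alpha\in A_i}u_\alpha=\sum_{\beta\in A_i'}v_\beta$, where each $u_\alpha$ and $v_\beta$ is a monomial of degree at most $2$ with coefficient $1$. Repetitions are allowed, and $|A_i|,|A_i'|=O(1)$. When $\Sigma_j=\kappa_j+y_j$ is substituted for all $j$, both sides of $E_i$ take the same real value $s_i\ge\kappa$.

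For each $i$, introduce Boolean variables $z_{\alpha\beta}$ for $(\alpha,\beta)\in A_i\times A_i'$. We encode
\begin{equation}\label{eq:rows}
\sum_\beta z_{\alpha\beta}=u_\alpha\quad(\alpha\in A_i),\qquad
\sum_\alpha z_{\alpha\beta}=v_\beta\quad(\beta\in A_i')
\end{equation}
by giving each prefix of each sum its own Boolean variable. A \emph{prefix constraint} says that a prefix equals the previous prefix, if any, plus the next $z_{\alpha\beta}$. An \emph{end constraint} says that the last prefix equals $u_\alpha$ or $v_\beta$. Finally, add the \emph{unit constraints} $x=0$ for $x\in X_L$. Each constraint involves at most three variables. Replace it by the clauses on those variables that exclude its violations. The result is $\Phi$.

\paragraph{The level-2 certificate.}
Let $\mathcal V$ be the span of the violating indicators on at most three variables. It contains the difference of the two sides of every constraint. Summing the equations~\eqref{eq:rows} shows that $g_0-y_0$ and each $g_i-g_{i-1}^2$ lie in $\mathcal V$. So does $g_L$. Since
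\[
g_{i-1}^2-y_i=(g_{i-1}-y_{i-1})^2+2y_{i-1}(g_{i-1}-y_{i-1}),
\]
induction shows that $g_i-y_i$ is a sum of squares from $\cJ_1$ modulo $\mathcal V$. For $i=L$ this says the same of $-y_L$. Divide by $y_L$.

\subsection{Matchings of non-integer size}

Consider one equation and drop the index $i$. Write $(s)_j=s(s-1)\cdots(s-j+1)$. Regard the $z_{\alpha\beta}$ as the edge indicators of an arbitrary partial matching between $A$ and $A'$. The products $z_M=\prod_{(\alpha,\beta)\in M}z_{\alpha\beta}$, over partial matchings $M$, form a basis of the functions of that matching. For real $s\ge|M|$, define
\[
T(z_M)=\frac1{(s)_{|M|}}\prod_{(\alpha,\beta)\in M}u_\alpha v_\beta
\]
and extend linearly. We use the relations $u_\alpha^2=u_\alpha$ and $v_\beta^2=v_\beta$ throughout.

For an integer $s=\sum u_\alpha=\sum v_\beta$, the map $T$ is the expectation over a random bijection between the indices with value $1$. We need its positivity for real $s$. Treating a size as a real parameter is an idea from~\cite{GriKnap,Pot} and, for the symmetric group, from~\cite{Del}.

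\begin{lemma}\label{lem:match}
For each $K$ there is $s_0$, independent of $A$ and $A'$, such that the following holds for all real $s\ge s_0$. Index a matrix by the nonempty matchings of size at most $K$ and put
\[
\Cov(M,M')=T(z_Mz_{M'})-T(z_M)T(z_{M'}).
\]
Then $\Cov\equiv QQ^{\mathsf T}$ modulo multiples, of degree $O(K)$, of $\sum u_\alpha-s$ and $\sum v_\beta-s$. Here $Q$ has $|A|^K|A'|^K$ columns, and each entry is a monomial of degree $O(K)$ times a number in $[-1,1]$.
\end{lemma}

\begin{proof}
For $\ba\in A^K$ and $\bb\in(A')^K$, put $z_{\ba\bb}=\prod_jz_{\alpha_j\beta_j}$, $u_\ba=\prod_ju_{\alpha_j}$ and $v_\bb=\prod_jv_{\beta_j}$. Every $z_M$ in the statement is some $z_{\ba\bb}$, so we may index $\Cov$ by all pairs $(\ba,\bb)$. Let $[\ba,\ba']$ denote the pattern of equalities among the $2K$ entries. By the definition of $T$,
\[
\Cov\big((\ba,\bb),(\ba',\bb')\big)=u_\ba u_{\ba'}v_\bb v_{\bb'}\;c_s([\ba,\ba'],[\bb,\bb']).
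\]
Here $c_s$ is an array of rational functions of $s$ that depends only on $K$ and has no poles for $s\ge2K$. We look for $Q$ of the form
\[
Q\big((\ba,\bb),(\bg,\bd)\big)=u_\ba u_\bg v_\bb v_\bd\;\xi([\ba,\bg],[\bb,\bd]),
\]
where $\xi$ is a real array indexed by pairs of patterns.

In an entry of $QQ^{\mathsf T}$, group the terms by the equality patterns of $(\ba,\ba',\bg)$ and of $(\bb,\bb',\bd)$. For $C\subseteq A$ and $u_C=\prod_{\alpha\in C}u_\alpha$, we have $u_C\sum_{\alpha\notin C}u_\alpha\equiv(s-|C|)u_C$. Suppose $(\ba,\ba')$ has $i$ distinct entries and the pattern gives $\bg$ another $j$. Applying this congruence $j$ times, the sum of $u_\ba u_{\ba'}u_\bg$ over such $\bg$ is congruent to $(s-i)_j\,u_\ba u_{\ba'}$. The same holds for $\bd$. Hence the entry is congruent to
\[
u_\ba u_{\ba'}v_\bb v_{\bb'}\;F_s(\xi)([\ba,\ba'],[\bb,\bb']),
\]
where $F$ is a polynomial map in $(s,\xi)$ that depends only on $K$.

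It remains to solve $F_s(\xi)=c_s$ with all entries of $\xi$ in $[-1,1]$. By the Tarski--Seidenberg theorem, the set of $s\ge2K$ for which this is possible is a finite union of points and intervals. It therefore suffices to show that it contains every integer $s\ge2K$.

For such $s$, take $A=A'=[s]$ and all $u_\alpha=v_\beta=1$. The congruences above become equalities. The matrix $\Cov$ is the covariance matrix of the $z_{\ba\bb}$ under a uniformly random bijection. Its diagonal entries are at most $1$, and it is invariant under $\mathrm{Sym}(A)\times\mathrm{Sym}(A')$. Its positive semidefinite square root is then also invariant and has entries in $[-1,1]$. The orbits of matrix positions correspond to pairs of patterns, all of which occur since $s\ge2K$. So the square root defines a solution $\xi$.
\end{proof}

\subsection{The lower bound for $\Phi$}

On a block with sum $\Sigma$, Grigoriev's functional is given by $\Kn_s(\prod_{x\in I}x)=(s)_{|I|}/(2\kappa)_{|I|}$. A direct computation gives $\Kn_s((\Sigma-s)f)=0$ when $\deg f<2\kappa$. We use the following result of~\cite{GriKnap}: $\Kn_s(f^2)\ge0$ whenever $\deg f\le s\le2\kappa-\deg f$.

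All polynomials in the block variables that occur below have degree at most some $\Delta=O(K^2)$ that does not depend on $\kappa$. Choose $\kappa>\max(\Delta,s_0,2K+1)$. Let $\omega$ be the product of the functionals $\Kn_{\kappa_i+y_i}$ on the blocks $X_i$. Let $\omega_0$ be the same product with the last factor replaced by evaluation at $0$. In degree at most $\Delta$, the following hold.
\begin{enumerate}
\item[(i)] $\omega$ kills the multiples of each $\Sigma_i-\kappa_i-y_i$. So it kills the multiples of $\sum_{A_i}u_\alpha-s_i$ and of $\sum_{A_i'}v_\beta-s_i$.
\item[(ii)] $\omega_0$ is nonnegative on squares, as a tensor product of positive semidefinite forms.
\item[(iii)] On a monomial containing a variable of $X_L$, we have $\omega_0=0$ and $|\omega|\le y_L$. On other monomials, $\omega=\omega_0$.
\end{enumerate}
For (iii), note that $|(y_L)_j|\le y_L(j-1)!$ for $j\ge1$, and that the other factors lie in $[0,1]$.

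Let $\Omega$ be the set of all choices of values for the block variables together with an arbitrary partial matching for each $i$. Interpret the prefix variables as prefix sums. Then every variable of $\Phi$ is a $0/1$ function on $\Omega$, and the prefix constraints hold identically. A member of $\cJ_j$ becomes a combination of terms $f(X)\prod_iz_{M_i}$ with $\deg f+\sum|M_i|\le j$. Using $T_i$ with parameter $s_i$ for the equation $E_i$, define
\[
T\Big(f(X)\prod_iz_{M_i}\Big)=f(X)\prod_iT_i(z_{M_i}),\qquad\lambda=\omega\circ T\ \text{ on }\cJ_{2K}.
\]
Clearly $\lambda(1)=1$.

\paragraph{Violating assignments.}
Let $|a|\le2K$, and suppose $a$ violates a constraint $c=0$. Then $e_a=e_ac/c(a)$ with $|c(a)|\ge1$. For a prefix constraint this is zero on $\Omega$. For a unit constraint, (iii) gives $|\lambda(e_a)|=O(y_L)$.

For an end constraint of a row, $c$ equals $\sum_\beta z_{\alpha\beta}-u_\alpha$ on $\Omega$. If $M$ covers $\alpha$, then $T_i(cz_M)=(1-u_\alpha)T_i(z_M)=0$. Otherwise
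\[
T_i(cz_M)=T_i(z_M)\,u_\alpha\,\frac{\sum_\beta v_\beta-s_i}{s_i-|M|}.
\]
So $\lambda(e_a)=0$ by (i). Columns are symmetric. In all cases $|\lambda(e_a)|=O(y_L)$.

\paragraph{Squares.}
Let $g\in\cJ_K$. For each nonempty $M_i$, substitute $z_{M_i}=T_i(z_{M_i})+\hat z_{M_i}$, which defines $\hat z_{M_i}$. This gives
\[
g=\sum_{|I|\le K}\ \sum_{\mathbf M=(M_i)_{i\in I}}g_{I,\mathbf M}(X)\prod_{i\in I}\hat z_{M_i}.
\]
The $g_{I,\mathbf M}$ have degree $O(K)$, and the absolute values of all their coefficients sum to at most $\poly(n)\|g\|$. The map $T$ is linear over polynomials in $X$, factors over different $i$, and kills each $\hat z_{M_i}$. So cross terms between different sets $I$ vanish, and
\[
T(g^2)=\sum_I\sum_{\mathbf M,\mathbf M'}g_{I,\mathbf M}\,g_{I,\mathbf M'}\prod_{i\in I}\Cov_i(M_i,M_i').
\]
By Lemma~\ref{lem:match} and (i), replacing each $\Cov_i$ by $Q_iQ_i^{\mathsf T}$ does not change the value of $\omega$. The result is a sum of squares of degree $O(K^2)$ whose coefficients have total absolute value at most $\poly(n)\|g\|^2$. By (ii), (iii) and Lemma~\ref{lem:norms},
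\[
\lambda(g^2)\ge-\poly(n)\,y_L\,U(g^2).
\]

Now apply $\lambda$ to a level-$K$ certificate for $-1$ of weight $w$. The two estimates give $1\le\poly(n)\,y_L\,w$. This proves Proposition~\ref{prop:cnf}. With Lemma~\ref{lem:translate}, it also proves the statement about $3$-CNFs in Theorem~\ref{th:lower}.

\subsection{Languages that are not Taylor}

We use gadget substitution as in~\cite{AO}, and we simulate constants by an indicator as in~\cite{BR}. Take $\chi$ from Theorem~\ref{th:known}, and introduce variables $\zeta_c$ for $c\in D$.

Let $C\subset\{0,1\}^3$ be the relation of a clause. A pp-definition of $\chi^{-1}(C)$ in $\Gamma^*$ gives an instance $G_C$ of $\CSP(\Gamma)$ on three main variables, the $\zeta_c$, and some auxiliary variables. A triple extends to a solution of $G_C$ with $\zeta_c=c$ for all $c$ exactly when it lies in $\chi^{-1}(C)$. Equalities in the definition are removed by identifying variables. This merges no two among the main variables and the $\zeta_c$, because $\chi^{-1}(C)$ is nonempty, has no constant coordinate, and has no two identical coordinates.

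We may assume $d'\ge\rho$. Take $\Phi$ for $K=6d'+2$, and pad short clauses by repeating a literal. Replace each clause by a copy of its gadget, with fresh auxiliary variables and shared $\zeta_c$. The new instance has $\Theta(L)$ variables. Let $e$ be the indicator that $\zeta_c=c$ for all $c$, and put $r=-e$.

\paragraph{Upper bound.}
Extend $\chi$ arbitrarily to $D$. Substitute $\chi(x)$ for each variable $x$ in the level-$2$ certificate for $-1$, and multiply by $e=e^2$. Squares remain squares. If $a$ violates a clause, then $e\cdot(e_a\circ\chi)$ vanishes wherever the gadget of that clause is satisfied. It is therefore a sum of violating indicators on the variables of $a$ and of that gadget. So $r$ has a certificate whose level depends only on $\Gamma$. Lemma~\ref{lem:translate}(1) gives $d_0$.

\paragraph{Lower bound.}
A proof of $r+\frac12\ge0$ of degree $2d'$ and magnitude $B$ gives a level-$2d'$ certificate of weight at most $2^{\poly(n)}B$. Make the following substitution in it. Set $\zeta_c=c$. Replace each main variable by a fixed $\chi$-preimage of the corresponding Boolean variable. Replace the auxiliary variables of each gadget by functions of the variables of its clause that satisfy the gadget whenever the clause holds.

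Then $r+\frac12$ becomes $-\frac12$, and $\cJ_j$ is mapped into $\cJ_{3j}$. A violating indicator becomes a $0/1$ function that vanishes wherever a certain clause holds. Counting the variables of that clause, it involves at most $12d'+3\le2K$ variables, so it is a sum of $O(1)$ violating indicators of $\Phi$. The new sum of squares has average at most $\|\sigma\|\le\poly(n)U(\sigma)$.

After doubling, we have a level-$K$ certificate for $-1$ from $\Phi$ of weight at most $2^{\poly(n)}B$. Proposition~\ref{prop:cnf} gives $B\ge2^{2^L-\poly(n)}=2^{2^{\Omega(n)}}$.\qed

\section{Conclusions and research directions}\label{sec:concl}

For a finite constraint language, property (P) has the same boundary as the tractability of the \CSP\ with constants and of bounded-degree ideal membership. Completeness of \PC\ is not needed for (P), and neither is an algorithm for the \CSP: the proof of Theorem~\ref{th:main} uses only the cyclic polymorphism.

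Three questions remain. First, like (P) itself, Theorem~\ref{th:main} allows a constant factor in the degree. It does not decide whether a refutation of a prescribed degree exists, and we do not know whether the factor can be removed. Second, Proposition~\ref{prop:cnf} gives a separate family of CNFs for each fixed degree. Hakoniemi's question concerns refutations of unrestricted degree, and our result does not settle it. An effective bound on $s_0$ in Lemma~\ref{lem:match} would be a first step. Third, it would be useful to have a common extension of Theorem~\ref{th:main} and the results of~\cite{Mas26} on constraints of unbounded arity.

\begin{thebibliography}{99}\small
\bibitem{AO} A.~Atserias and J.~Ochremiak. Proof complexity meets algebra. \emph{ACM Trans. Comput. Log.}, 20(1), 2019.
\bibitem{BK} L.~Barto and M.~Kozik. Absorbing subalgebras, cyclic terms, and the constraint satisfaction problem. \emph{Log. Methods Comput. Sci.}, 8(1), 2012.
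\bibitem{BKW} L.~Barto, A.~Krokhin, and R.~Willard. Polymorphisms, and how to use them. \emph{Dagstuhl Follow-Ups}, 7:1--44, 2017.
\bibitem{BM} A.~Bortolotti and M.~Mastrolilli. Ideal membership in Polynomial Calculus: complexity and reductions. arXiv:2609.28243, 2026.
\bibitem{BMPV} A.~Bortolotti, M.~Mastrolilli, M.~Palomba, and L.~F. Vargas. On the bit size of Sum-of-Squares proofs for symmetric formulations. arXiv:2509.06928, 2025.
\bibitem{BMV} A.~Bortolotti, M.~Mastrolilli, and L.~F. Vargas. On the degree automatability of Sum-of-Squares proofs. arXiv:2504.17756, 2025.
\bibitem{Bul} A.~Bulatov. A dichotomy theorem for nonuniform CSPs. In \emph{FOCS}, pages 319--330, 2017.
\bibitem{BJK} A.~Bulatov, P.~Jeavons, and A.~Krokhin. Classifying the complexity of constraints using finite algebras. \emph{SIAM J. Comput.}, 34(3):720--742, 2005.
\bibitem{BR} A.~Bulatov and A.~Rafiey. On the complexity of CSP-based ideal membership problems. In \emph{STOC}, pages 436--449, 2022. arXiv:2011.03700.
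\bibitem{BRab} A.~Bulatov and A.~Rafiey. The ideal membership problem and abelian groups. In \emph{STACS}, 2022.
\bibitem{Del} P.~Deligne. La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel. In \emph{Algebraic Groups and Homogeneous Spaces}, Tata Institute, 2007.
\bibitem{GPS} S.~Gribling, S.~Polak, and L.~Slot. A note on the computational complexity of the moment-SOS hierarchy for polynomial optimization. In \emph{ISSAC}, pages 280--288, 2023.
\bibitem{GriKnap} D.~Grigoriev. Complexity of Positivstellensatz proofs for the knapsack. \emph{Comput. Complexity}, 10(2):139--154, 2001.
\bibitem{GriPar} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 259:613--622, 2001.
\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
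\bibitem{Hak} T.~Hakoniemi. Monomial size vs.\ bit-complexity in Sums-of-Squares and Polynomial Calculus. In \emph{LICS}, 2021.
\bibitem{Mas21} M.~Mastrolilli. The complexity of the ideal membership problem for constrained problems over the Boolean domain. \emph{ACM Trans. Algorithms}, 17(4), 2021.
\bibitem{Mas26} M.~Mastrolilli. Vanishing ideals and the computational tractability of Sum-of-Squares over Boolean domains. arXiv:2609.37929, 2026.
\bibitem{OD} R.~O'Donnell. SOS is not obviously automatizable, even approximately. In \emph{ITCS}, 2017.
\bibitem{Pot} A.~Potechin. Sum of squares lower bounds from symmetry and a good story. In \emph{ITCS}, 2019.
\bibitem{RW} P.~Raghavendra and B.~Weitz. On the bit complexity of Sum-of-Squares proofs. In \emph{ICALP}, 2017.
\bibitem{Zhuk} D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM}, 67(5), 2020.
\end{thebibliography}

\appendix
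\section{Finding the proof}

We prove Corollary~\ref{cor:search} by the standard method of solving approximately and repairing the residual. A Boolean version appears in~\cite{Mas26}.

Let $K=6d$, and let $\mathbf u$ list the $e_a$ with $|a|\le K$. The proof of Theorem~\ref{th:main} and Lemma~\ref{lem:norms} give a computable $W=2^{\poly(n)}(1+\|r\|_\infty)$ such that
\[
f_{G,c}:=r-\mathbf u^{\mathsf T}G\mathbf u-\sum_{a\text{ violating},\ |a|\le2K}c_ae_a
\]
is the zero function for some $G\succeq0$ and $c$ with entries at most $W$ in absolute value. The set of all pairs $(G,c)$ with $G\succeq0$ and this bound is a convex body. It has explicit inner and outer balls and a polynomial-time separation oracle. The largest absolute coefficient of the reduced polynomial of $f_{G,c}$ is a convex function on it with minimum $0$.

The ellipsoid method~\cite{GLS} finds a rational point arbitrarily close to the body at which this function is arbitrarily small. The time is polynomial in the input size and the number of accuracy bits. Adding a small multiple of the identity makes $G$ positive semidefinite. Expanding each monomial in indicators, we may thus arrange that $f_{G,c}=\sum_{|a|\le2K}\gamma_ae_a$ with $\sum|\gamma_a|\le\varepsilon$.

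Each such $e_a$ is a product $uv$ of two indicators in $\cJ_K$, and
\[
1\pm uv=\tfrac12\big((u\pm v)^2+(1-u)^2+(1-v)^2\big).
\]
So $\varepsilon+f_{G,c}$ is an explicit nonnegative rational combination of squares. This gives a rational level-$K$ certificate for $r+\varepsilon$, which the proof of Lemma~\ref{lem:translate}(1) converts into an \sos\ proof in polynomial time. For a refutation, take $r=-1$ and $\varepsilon=\frac12$, and double the result.\qed

\end{document}
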